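\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,mathrsfs,enumitem,hyperref}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\one{\mathbf{1}}
\def\R{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\sP{\mathsf{P}}
\def\sN{\mathsf{N}}
\def\sfc{\mathsf{c}}
\def\sfs{\mathsf{s}}
\def\sfh{\mathsf{h}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Macdonald Processes at Fixed $q$ and $t$]{Macdonald Processes at Fixed $q$ and $t$: Limit Shapes, Large Deviations, and Applications}
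\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large random partitions under the Macdonald measure, with $q,t\in[0,1)$ fixed and with two unrelated positive specializations of size $L$. We prove that the Young diagram concentrates at speed $L^2$ around a deterministic curve. This curve is the saddle value of a solution to a linear elliptic equation in a strip, whose coefficient is given by an integral equation of Lieb type. We also find the leading asymptotics of skew Macdonald polynomials, through a large deviation principle with an explicit surface tension. As an application we obtain the hydrodynamic limit of the $(2+1)$-dimensional $q$-Whittaker growth model at fixed $q$, and we show that its speed of growth has the anisotropic KPZ signature at every interior slope.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

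\subsection{Overview}

The Macdonald measure of A.~Borodin and I.~Corwin \cite{BC14} is a probability distribution on integer partitions. Its extreme rows and columns record the state of many solvable models in the Kardar--Parisi--Zhang (KPZ) class, among them the $q$-TASEP, the stochastic six-vertex model, and the $q$-deformed polynuclear growth ($q$-PNG) model.

Fix $q,t\in[0,1)$. Let $p_k$ be the power sums, let $P_\lambda,Q_\lambda$ be the Macdonald symmetric functions \cite{Mac95}, and put
\begin{equation}\label{eq:Gamma}
w_k=\frac{1-t^k}{1-q^k},\qquad
\Gamma_\alpha(a)=\exp\sum_{k\ge1}\frac{w_ka^k}{k}p_k,\qquad
\Gamma_\beta(b)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}b^k}{k}p_k .
\end{equation}
Two finite lists $(a_i),(b_i)$ of nonnegative numbers and a number $\gamma\ge0$ define a specialization $\rho$ by
\begin{equation}
\sum_\lambda Q_\lambda(\rho)P_\lambda=\Gamma(\rho)=\e^{\gamma p_1}\prod_i\Gamma_\alpha(a_i)\prod_i\Gamma_\beta(b_i).
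\end{equation}
If infinite lists are allowed, every specialization that is nonnegative on the $P_\lambda$ has this form \cite{Mat19}. The \emph{Macdonald measure} with specializations $\rho^+,\rho^-$ is
\begin{equation}\label{eq:measure}
\mathbb P(\lambda)=\cZ^{-1}P_\lambda(\rho^+)\,Q_\lambda(\rho^-).
\end{equation}
We encode $\lambda$ by its Maya diagram $\mathscr D(\lambda)=\{\lambda_i-i+\frac12:i\ge1\}$. We call its points \emph{particles} and the other half-integers \emph{holes}. The height $\sfh_\lambda(c)$ is the number of particles to the right of $c\in\mathbb Z$. We interpolate it linearly and set $h^L_\lambda(u)=L^{-1}\sfh_\lambda(Lu)$. The empty partition has $h^L_\varnothing(u)=[-u]_+$, where $[x]_+=\max\{x,0\}$, and $\int(h^L_\lambda-[-u]_+)\,\d u=|\lambda|/L^2$.

\medskip

For $q=t$ the measure \eqref{eq:measure} is determinantal and its global behavior is well understood. The theory began with the variational analysis of the Plancherel measure by B.~Logan and L.~Shepp \cite{LS77} and by A.~Vershik and S.~Kerov \cite{VK77}. It continued with the Schur process \cite{OR03}, the variational principle for tilings \cite{CKP01,KO07}, and the growth model of A.~Borodin and P.~Ferrari \cite{BF14}.

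For fixed $q\ne t$, the available asymptotics concern the edge of the diagram. Our starting point is the work of M.~Cafasso, M.~Mucciconi, and G.~Ruzza \cite{CMR26}. Completing \cite{DLM25}, they compute in elliptic functions the lower-tail rate function of the $q$-PNG height, which is distributed as the first row of \eqref{eq:measure} for $t=0$ and Plancherel specializations. They reach it through an identity, going back to \cite{Bor18,ABW23}, with a multiplicative average of the ordinary Plancherel measure. That identity sees only the first row. The same limitation affects the Macdonald difference operators, whose eigenvalues are dominated by the edge unless $q,t\to1$. Bulk results have accordingly been obtained in the limit $q,t\to1$ \cite{Ahn20}, or $q\to1$ with $t=0$ \cite{BCF18}. At fixed $t$ and $q=0$, E.~Dimitrov \cite{Dim18} found the shape of the base of a random plane partition and noted that the bulk was out of reach of those methods. The recent law of large numbers of V.~Gorin \cite{Gor26} treats another regime, in which individual rows and columns have length proportional to $|\lambda|$.

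In this paper we determine the shape of the whole diagram for all $q,t\in[0,1)$, together with the variational principle behind it. We assume no relation between $\rho^+$ and $\rho^-$. This is essential for growth models, where one specialization counts levels and the other measures time.

\subsection{Results}

\subsubsection{Limit shapes}

The dependence on $q$ and $t$ enters through one function of one variable.

\begin{definition}[Dressed charge]\label{def:Z}
Let $K(\theta)=2\sum_{k\ge1}(w_k-1)\cos k\theta$. For $B\in[0,\pi]$, let $\chi_B$ be the solution of
\begin{equation}\label{eq:Lieb}
\chi_B(\theta)+\int_{-B}^BK(\theta-\theta')\,\chi_B(\theta')\,\frac{\d\theta'}{2\pi}=1 .
\end{equation}
We set
\[
Z(B)=\chi_B(B),\qquad m(B)=\frac1\pi\int_0^BZ(B')^2\,\d B',\qquad \sfs_1(B)=\frac12\int_{-B}^B\chi_B(\theta)\cos\theta\,\d\theta .
\]
\end{definition}

We will see that $Z$ is positive and analytic and that $m$ increases from $0$ to $1$.

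\begin{definition}[$Z$-harmonic functions]\label{def:omega}
Let $\SS=\R\times(0,\pi)$, with points $z=(\xi,B)$. A function $f$ is \emph{$Z$-harmonic} if $\operatorname{div}\bigl(Z(B)^{-2}\nabla f\bigr)=0$. Let $\omega_\alpha$ be the bounded $Z$-harmonic function on $\SS$ with boundary values $1$ on the ray $\{\xi>0,B=0\}$ and $0$ elsewhere. Define $\omega_\beta$ in the same way with the ray $\{\xi>0,B=\pi\}$, and let $\omega_\gamma=\pi^{-1}\e^\xi\sfs_1(B)$.
\end{definition}

Let $\rho^\pm=\rho_L^\pm$ depend on a large parameter $L$. We assume that all $a_i^\pm,b_i^\pm$ lie in $[0,r]$ for a fixed $r<1$ and that
\begin{equation}\label{eq:scaling}
\frac1L\sum_i\delta_{a^\pm_i}\to\mathsf a^\pm,\qquad \frac1L\sum_i\delta_{b_i^\pm}\to\mathsf b^\pm,\qquad \frac{\gamma^\pm_L}L\to\gamma^\pm ,
\end{equation}
weakly, for finite measures $\mathsf a^\pm,\mathsf b^\pm$. Define
\begin{equation}\label{eq:Omega}
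\Omega(\xi,B)=\sum_\pm\Bigl[\int\omega_\alpha(\pm\xi+\log a,B)\,\d\mathsf a^\pm(a)+\int\omega_\beta(\pm\xi+\log b,B)\,\d\mathsf b^\pm(b)+\gamma^\pm\omega_\gamma(\pm\xi,B)\Bigr]
\end{equation}
and
\begin{equation}\label{eq:pass}
h(u)=\inf_{\mathcal C}\ \max_{(\xi,B)\in\mathcal C}\ \bigl[\Omega(\xi,B)-u\,m(B)\bigr].
\end{equation}
The infimum is over continuous paths $\mathcal C$ from $(0,0)$ to $(0,\pi)$ that lie in $\SS$ except for their endpoints.

\begin{theorem}[Limit shape]\label{thm:shape}
Let $q,t\in[0,1)$ and assume \eqref{eq:scaling}.
\begin{enumerate}[leftmargin=*]
\item For every $\delta>0$ there is $c>0$ such that, for all large $L$,
\[
\mathbb P\Bigl(\sup_{u\in\R}|h^L_\lambda(u)-h(u)|>\delta\Bigr)\le\e^{-cL^2}.
\]
\item Suppose that $\mathsf a^\pm,\mathsf b^\pm$ have finite support and that $\Omega\not\equiv0$. Then $\Omega-um$ has at most one critical point in $\SS$. If $z=(\xi,B)$ is such a point, it is a nondegenerate saddle, $h(u)=\Omega(z)-um(B)$, and the particle density is $-h'(u)=m(B)$.
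\end{enumerate}
\end{theorem}

\begin{remark}
For $q=t$ we have $Z\equiv1$. Then $\pi(\Omega-um)$ is the imaginary part of the action in the double contour integral of \cite{OR03}, in the variable $\e^{\xi+\i B}$. For $q\neq t$ the function $Z$ is not constant, since $Z'(0)=-K(0)/\pi\ne0$.
\end{remark}

\begin{remark}\label{rem:scale}
The measure \eqref{eq:measure} does not change if the parameters of $\rho^+$ are multiplied by a constant and those of $\rho^-$ are divided by it. This translates $\Omega$ in $\xi$. The assumption $r<1$ is therefore a condition on products of parameters.
\end{remark}

\subsubsection{Large deviations}

A skew Macdonald polynomial is a sum over chains of partitions,
\begin{equation}\label{eq:chains}
P_{\lambda/\mu}(x_1,\dots,x_N)=\sum_{\mu=\lambda^0\prec\lambda^1\prec\dots\prec\lambda^N=\lambda}\ \prod_{n=1}^NP_{\lambda^n/\lambda^{n-1}}(x_n),
\end{equation}
where $\prec$ means that the two partitions differ by a horizontal strip. A chain is a lozenge tiling, and for $q\ne t$ the lozenges interact. Its height function is $h^L(u,n/L)=h^L_{\lambda^n}(u)$, interpolated in the second variable. The slope $(m,J)=(-\partial_uh,\partial_sh)$ of any limit $h(u,s)$ lies in the triangle $\triangle=\{m,J\ge0,\ m+J\le1\}$.

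\begin{definition}[Surface tension]\label{def:sigma}
For $(m(B),J)\in\triangle$ we set
\[
\sigma\bigl(m(B),J\bigr)=\inf_{\xi\in\R}\Bigl[\int_{-\infty}^\xi\omega_\alpha(\xi',B)\,\d\xi'-J\xi\Bigr].
\]
\end{definition}

Let $\mu_L,\lambda_L$ have $O(L)$ rows and columns, and assume that $h^L_{\mu_L}\to h_0$ and $h^L_{\lambda_L}\to h_1$ uniformly. Let $N=\lfloor TL\rfloor$ and $x_n=x(n/L)$, where $x:[0,T]\to(0,\infty)$ is continuous, and assume that at least one chain exists for each $L$. Let $\mathcal H$ be the compact set of Lipschitz functions on $\R\times[0,T]$ with slope in $\triangle$ and boundary values $h_0,h_1$. For $h\in\mathcal H$ put
\begin{equation}\label{eq:S}
\cS[h]=\int_0^T\!\!\int_\R\bigl[\sigma(-\partial_uh,\partial_sh)+\partial_sh\,\log x(s)\bigr]\,\d u\,\d s .
\end{equation}

\begin{theorem}[Variational principle]\label{thm:ldp}
Let $q,t\in[0,1)$. Then
\[
\lim_{L\to\infty}L^{-2}\log P_{\lambda_L/\mu_L}(x_1,\dots,x_N)=\max_{\mathcal H}\cS .
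\]
If a chain is drawn with probability proportional to its weight in \eqref{eq:chains}, then $h^L$ satisfies a large deviation principle in the uniform norm. The speed is $L^2$, and the rate function is $\max_{\mathcal H}\cS-\cS[h]$ on $\mathcal H$ and $+\infty$ elsewhere. The function $\sigma$ is concave and vanishes on $\partial\triangle$. In the interior of $\triangle$ it is analytic and
\begin{equation}\label{eq:MA}
\det\operatorname{Hess}\sigma\bigl(m(B),J\bigr)=\pi^2Z(B)^{-4}.
\end{equation}
\end{theorem}

For $q=t$ this is the theorem of H.~Cohn, R.~Kenyon, and J.~Propp \cite{CKP01} for lozenge tilings of a strip, and \eqref{eq:MA} is the Monge--Amp\`ere equation of \cite{KOS06}.

\subsection{Methods}

We treat multiplication by $\Gamma(\rho)$ as a transfer operator, as in \cite{DP16}, but we never diagonalize it on a ring. The first step is a bound on its norm on partitions contained in a rectangle (Lemma~\ref{lem:box}). We factor the operator in two. One factor is estimated in the spectral variables attached to the rows, and the other in those attached to the columns. The best factorization is given by an equation of the form \eqref{eq:Lieb}. This replaces any analysis of Bethe roots.

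The second step is a steepest descent for operators. We conjugate the transfer operators by a slowly varying diagonal matrix built from a $g$-function, and multiply the local norm bounds. A zero-curvature identity shows that the product equals the partition function $\cZ$ to leading order (Proposition~\ref{prop:sum}). Since nothing has been lost, a perturbation of $g$ gives Theorem~\ref{thm:shape}. The same fact shows that the local bounds are sharp, which gives Theorem~\ref{thm:ldp}.

Several ideas come from elsewhere. Equation \eqref{eq:Lieb} and the dressing operation belong to the Bethe ansatz literature \cite{LL63,KBI93}, and the differential equations of Lemma~\ref{lem:Krein} are those of M.~Krein \cite{Kre55}. R.~Kenyon and I.~Prause \cite{KP22} described limit shapes as envelopes of planes whose coefficients are harmonic for a variable conductance; see also \cite{GBDJ19}. The role of commuting transfer matrices in limit shapes was studied in \cite{RS17}, and the gluing argument of Section~\ref{sec:ldp} follows \cite{CKP01}. For limit shapes in other non-determinantal integrable models, see \cite{GKW21,Buf26,BO26}.

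\subsection{Open directions}

We do not treat fluctuations. One expects a Gaussian field with Dirichlet form $\int Z^{-2}|\nabla f|^2$ in the coordinate $z$. Theorem~\ref{thm:shape} also does not control individual extreme rows. Finally, Theorem~\ref{thm:ldp} does not cover Plancherel specializations, although Theorem~\ref{thm:shape} does. Such an extension would describe the whole $q$-PNG partition in the lower-tail regime of \cite{CMR26}.

\section{Applications}

\subsection{The $q$-Whittaker growth model}

Let $t=0$. The $q$-Whittaker growth model \cite[Section~3.3]{BC14} is a Markov process on interlacing arrays $\lambda^1\prec\lambda^2\prec\cdots$, where $\lambda^n$ has at most $n$ rows. All partitions are initially empty. The entry $\lambda^n_k$ increases by one at rate
\[
\frac{\bigl(1-q^{\lambda^{n-1}_{k-1}-\lambda^n_k}\bigr)\bigl(1-q^{\lambda^n_k-\lambda^n_{k+1}+1}\bigr)}{1-q^{\lambda^n_k-\lambda^{n-1}_k+1}},
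\]
where factors that involve missing entries are omitted. It pushes the entries $\lambda^{n+1}_k,\lambda^{n+2}_k,\dots$ that were equal to it. The entries $\lambda^n_n$ form the $q$-TASEP, and $q=0$ is the model of \cite{BF14}. By \cite{BC14}, the law of $\lambda^n$ at time $\gamma$ is \eqref{eq:measure} with $\Gamma(\rho^+)=\Gamma_\alpha(1)^n$ and $\Gamma(\rho^-)=\e^{\gamma p_1}$. Stationary measures on a torus were identified in \cite{CT16}. To our knowledge the hydrodynamic limit at fixed $q>0$ has not been determined before.

By Lemma~\ref{lem:series}, $z\mapsto(m,\omega_\alpha)$ is a diffeomorphism from $\SS$ onto the interior of $\triangle$. We define the \emph{speed} $v$ on that interior by
\begin{equation}
v\bigl(m(B),\omega_\alpha(\xi,B)\bigr)=\pi^{-1}\e^{-\xi}\,\sfs_1(B).
\end{equation}

\begin{theorem}[Hydrodynamic limit]\label{thm:growth}
Let $q\in[0,1)$ and $\nu,\tau>0$. The rescaled height of $\lambda^{\lfloor\nu L\rfloor}$ at time $\tau L$ converges in probability, uniformly in $u$, to
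\[
h(u,\nu,\tau)=\inf_{\mathcal C}\max_{\mathcal C}\bigl[\nu\,\omega_\alpha(\xi,B)+\tau\,\omega_\gamma(-\xi,B)-u\,m(B)\bigr],
\]
where $\mathcal C$ runs from $(-1,0)$ to $(-1,\pi)$. On the open set of $(u,\nu,\tau)$ for which the bracket has a critical point in $\SS$,
\begin{equation}\label{eq:hydro}
\partial_\tau h=v(-\partial_uh,\partial_\nu h).
\end{equation}
Every interior slope occurs on this set, and $\det\operatorname{Hess}v<0$ at every interior slope.
\end{theorem}

\begin{proof}
The convergence is Theorem~\ref{thm:shape}(1), after the rescaling of Remark~\ref{rem:scale} with $a=\e^{-1}$. A nondegenerate critical point depends smoothly on $(u,\nu,\tau)$. Theorem~\ref{thm:shape}(2) therefore gives $(-\partial_uh,\partial_\nu h,\partial_\tau h)=(m,\omega_\alpha,\omega_\gamma(-\xi,B))$ at that point, which is \eqref{eq:hydro}.

Now fix $z\in\SS$ and take $\tau=1$. The first term of the bracket increases strictly in $\xi$ and the second decreases strictly. So there is $\nu>0$ for which the $\xi$-derivative vanishes at $z$, and then there is $u$ for which the $B$-derivative vanishes. In the coordinates $(m,J)$ the bracket is $v+\nu J-um$. It has a nondegenerate saddle at the chosen point, so $\det\operatorname{Hess}v<0$.
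\end{proof}

A negative determinant is D.~Wolf's criterion \cite{Wol91} for the anisotropic KPZ class. It is predicted to hold for growth processes that preserve a family of Gibbs measures \cite{BT18}.

\begin{remark}
The formula can be checked at the edge. On the ray $\{\xi>0,B=0\}$, Lemma~\ref{lem:series} turns the vanishing of the $B$-derivative into $u+\nu=\tau x-\nu\sum_{k\ge1}x^k/(1-q^k)$, with $x=\e^{-\xi}$. The maximum over $x$ is the known law of large numbers for the $q$-TASEP \cite{FV15}.
\end{remark}

\subsection{The $q$-PNG and stochastic six-vertex models}

The partition behind the droplet $q$-PNG model has $t=0$ and $\Gamma(\rho^\pm)=\e^{Lp_1}$. In this simplest case $\Omega=\frac2\pi\sfs_1(B)\cosh\xi$, and the saddle stays on the line $\xi=0$. The density equals $m(B)$ at $u=2\sfs_1'(B)/Z(B)^2$, which ranges over $[-2(1-q),2]$. For $q=0$ this is the Vershik--Kerov--Logan--Shepp density. Theorem~\ref{thm:shape} also allows further parameters $a_i^\pm,b_i^\pm$, and then the saddle leaves that line.

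The height of the stochastic six-vertex model with step boundary data is determined in law by the first column of \eqref{eq:measure}, with $q=0$ and $\Gamma(\rho^\pm)=\Gamma_\alpha(a^\pm)^{N^\pm}$ \cite{BBW16}. Let $N^\pm=\lfloor T^\pm L\rfloor$ and $a^+a^-<1$. Take partitions $\lambda_L$ of positive probability, with $O(L)$ columns, such that $h^L_{\lambda_L}\to h_1$. Theorem~\ref{thm:ldp} and Appendix~\ref{app} give
\begin{equation}
\lim_{L\to\infty}L^{-2}\log\mathbb P(\lambda_L)=\max\cS^++\max\cS^--T^+T^-\log\frac{1-ta^+a^-}{1-a^+a^-}.
\end{equation}
Here $\cS^\pm$ is \eqref{eq:S} with $T=T^\pm$, $x\equiv a^\pm$, and boundary values $[-u]_+$ and $h_1$. For this measure the formula plays the part that the hook integral of \cite{LS77,VK77} plays for the Plancherel measure.

\section{Dressing and $Z$-harmonic functions}\label{sec:Z}

\subsection{Krein's equations}

A bar denotes the mean over the circle, and $*$ denotes convolution with respect to $\d\theta/2\pi$. The operator $W=1+K*$ fixes constants and multiplies $\e^{\pm\i k\theta}$ by $w_k$. Since $1-t\le w_k\le(1-q)^{-1}$, its compression to $L^2(I)$, where $I=[-B,B]$, is positive and invertible. So every $f\in C^1[-\pi,\pi]$ has a unique \emph{dressing} $f^B$, defined on $[-\pi,\pi]$ by
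\[
f^B+K*(\one_If^B)=f ,
\]
and $\|f^B\|_\infty\le C\|f\|_\infty$. We have $\chi_B=1^B$. Since $K$ is analytic, $Z$ is analytic on $[0,\pi]$. For real $k>0$ we set
\[
\sfc_k(B)=Z(B)^{-1}(\cos k\theta)^B(B),\qquad \sfs_k(B)=Z(B)\,(\sin k\theta)^B(B).
\]

\begin{lemma}\label{lem:Krein}
\begin{enumerate}[leftmargin=*]
\item We have $\chi_B>0$. Exchanging $q$ and $t$ replaces $Z(B)$ by $Z(\pi-B)$.
\item We have $\sfc_k'=-kZ^{-2}\sfs_k$ and $\sfs_k'=kZ^2\sfc_k$. Moreover $m(B)=\overline{\one_I\chi_B}$ and $\sfs_k(B)=\frac k2\int_I\chi_B\cos k\theta\,\d\theta$.
\item The functions $\sfs_k$, $k\in\mathbb N$, vanish at $0$ and $\pi$ and form an orthogonal basis of $L^2(Z^{-2}\d B)$. For these $k$,
\[
\int_0^\pi\frac{\sfs_k^2}{Z^{2}}\,\d B=\frac{\pi}{2w_k},\qquad \sfc_k(0)=1,\qquad \sfc_k(\pi)=\frac{(-1)^k}{w_k}.
\]
On $(0,\pi)$ we have $\sfs_1>0$ and $|\sfs_k|\le Ck\,\sfs_1$.
\end{enumerate}
\end{lemma}

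\begin{proof}
(1) Let $\mathsf p_x=\sum_{k\in\mathbb Z}x^{|k|}\e^{\i k\theta}>0$ be the Poisson kernel. Comparing Fourier coefficients, \eqref{eq:Lieb} is equivalent to
\[
\chi_B=\mathsf p_t*(\one_I\chi_B)+\mathsf p_q*(\one_{I^c}\chi_B),\qquad\overline{\chi_B}=1 .
\]
So $\chi_B$ is the unique invariant density of a Markov kernel that is bounded below by a positive constant. Hence it is positive. A rotation by $\pi$ gives the symmetry.

(2) Let $R_\pm$ be the dressing of $K(\theta\mp B)/2\pi$. Differentiating the equation for $f^B$, and integrating by parts in the second formula, gives
\begin{equation}\label{eq:dB}
\partial_Bf^B=-f^B(B)R_+-f^B(-B)R_-,\qquad \partial_\theta f^B=(f')^B+f^B(B)R_+-f^B(-B)R_- .
\end{equation}
Hence $\frac{\d}{\d B}f^B(B)=(f')^B(B)-2R_-(B)f^B(-B)$. The choices $f=1,\cos k\theta,\sin k\theta$ give $Z'=-2R_-(B)Z$ and the two differential equations.

The dressing is symmetric on $L^2(I)$, so $\int_IfR_\pm\,\d\theta=f(\pm B)-f^B(\pm B)$. For even $f$, \eqref{eq:dB} then gives $\frac{\d}{\d B}\int_I\chi_Bf\,\d\theta=2Zf^B(B)$. Take $f=1$ and $f=\cos k\theta$.

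(3) Since $\chi_\pi\equiv1$, part (2) gives $m(\pi)=1$ and $\sfs_k(\pi)=\sin k\pi$ for all real $k>0$. Also $-(Z^{-2}\sfs_k')'=k^2Z^{-2}\sfs_k$ and $\sfs_k(0)=0$. So the Dirichlet eigenvalues of this regular Sturm--Liouville problem are exactly $k^2$, $k\in\mathbb N$. The values of $\sfc_k$ follow from the definition. For $k\in\mathbb N$ and real $l$, Green's formula reads
\[
(l^2-k^2)\int_0^\pi\sfs_k\sfs_lZ^{-2}\,\d B=k\,\sfc_k(\pi)\sin l\pi ,
\]
and $l\to k$ gives the norm. The ground state $\sfs_1$ is positive and has simple zeros at $0$ and $\pi$. Together with $|\sfs_k'|\le Ck$ this gives the last bound.
\end{proof}

\subsection{Local free energies}

The $Z$-harmonic functions are those of a planar Brownian motion with a bounded vertical drift, and $\omega_\alpha,\omega_\beta$ are its exit probabilities. The maximum principle holds for bounded solutions, even if finitely many boundary points are ignored. Every $Z$-harmonic $f$ has a conjugate $f^*$, defined up to a constant by
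\begin{equation}\label{eq:conj}
\d f^*=\pi Z^{-2}\,(f_B\,\d\xi-f_\xi\,\d B).
\end{equation}
For example $m^*=\xi$, and the conjugate of $\pi^{-1}\e^{k\xi}\sfs_k$ is $\e^{k\xi}\sfc_k$.

A \emph{type} is one of the series $\Gamma=\Gamma_\alpha(a)$, $\Gamma_\beta(b)$, or $\e^{p_1}$. We write it as $\Gamma=\exp\sum_kf_kp_k$. To the three cases we attach, respectively, the function
\[
\omega=\omega_\alpha(\xi+\log a,B),\quad \omega_\beta(\xi+\log b,B),\quad \omega_\gamma(\xi,B)
\]
and the abscissa $\xi_0=-\log a,\ -\log b,\ +\infty$. We define the local free energy and pressure of the type by
\[
\cE\bigl(\xi,m(B)\bigr)=\int_{-\infty}^\xi\omega(\xi',B)\,\d\xi',\qquad \sP(\xi,y)=\max_{0\le m\le1}\bigl[\cE(\xi,m)-ym\bigr].
\]
The symbols $\cE_\alpha,\cE_\beta,\sP_\beta$ refer to $a=b=1$.

\begin{lemma}\label{lem:series}
For each type, $\omega_\xi>0$ in $\SS$, and $\omega^*:=\partial_m\cE$ is a conjugate of $\omega$. For $\xi<\xi_0$,
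\begin{equation}\label{eq:series}
\omega=\frac1\pi\sum_{k\ge1}f_k\e^{k\xi}\sfs_k(B),\qquad \omega^*=\sum_{k\ge1}f_k\e^{k\xi}\sfc_k(B).
\end{equation}
The function $\cE$ is continuous on $\R\times[0,1]$ and strictly concave in $m$. Moreover
\begin{equation}\label{eq:reflect}
\omega_\alpha(\xi,B)+\omega_\alpha(-\xi,B)=1-m,\qquad \omega_\beta(\xi,B)+\omega_\beta(-\xi,B)=m,
\end{equation}
\begin{equation}\label{eq:reflectE}
\cE_\beta(\xi,m)=m\xi+\cE_\beta(-\xi,m),\qquad \cE^{q,t}_\alpha(\xi,m)=\cE^{t,q}_\beta(\xi,1-m).
\end{equation}
\end{lemma}

\begin{proof}
Translation invariance and the strong maximum principle give $\omega_\xi>0$. The two sides of each identity in \eqref{eq:reflect} have the same boundary values.

For $\e^{p_1}$, \eqref{eq:series} is the definition. In the other cases we may take $a=b=1$. On $\xi<0$, the coefficient of $\sfs_k$ in $\omega$ is a bounded solution of $F''=k^2F$, hence a multiple of $\e^{k\xi}$. At $\xi=0$ we have $\omega_\alpha=(1-m)/2$ and $\omega_\beta=m/2$. Integration by parts, using $\int_0^\pi Z^2\sfc_k\,\d B=0$, gives
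\[
\int_0^\pi(1-m)\frac{\sfs_k}{Z^2}\,\d B=\frac1k,\qquad \int_0^\pi m\,\frac{\sfs_k}{Z^2}\,\d B=\frac{(-1)^{k-1}}{kw_k}.
\]
Dividing by the norms yields the coefficients in \eqref{eq:Gamma}. The series for $\omega^*$ follows by integrating in $\xi$ and differentiating in $m$. It is a conjugate of $\omega$ for $\xi<\xi_0$, and on all of $\SS$ by analyticity. In particular $\omega^*_B<0$, which is the concavity. Finally, \eqref{eq:reflectE} follows from \eqref{eq:reflect} and Lemma~\ref{lem:Krein}(1).
\end{proof}

We write $\cP(z)=\cE-m\omega^*$. By concavity and Lemma~\ref{lem:series},
\begin{equation}\label{eq:P}
\cP(z)=\sP\bigl(\xi,\omega^*(z)\bigr),\qquad \d\cP=\omega\,\d\xi-m\,\d\omega^* .
\end{equation}
For $\xi<\xi_0$ we have $\cE(\xi,0)=\cE(\xi,1)=0$. Hence, for these $\xi$,
\begin{equation}\label{eq:ends}
\cP(\xi,0)=0,\qquad \cP(\xi,\pi)+\omega^*(\xi,\pi)=0 .
\end{equation}

\begin{lemma}\label{lem:Fermi}
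Fix a type, $\xi<\xi_0$, and $B\in[0,\pi]$. Let $V(\theta)=\sum_kf_k\e^{k\xi}\cos k\theta$. There are even Lipschitz functions $\phi_\pm\ge0$ on the circle such that
\[
V=\bigl(\overline{\phi_-}-\phi_-\bigr)+W\bigl(\phi_+-\overline{\phi_+}\bigr),\qquad m\,\overline{\phi_-}+(1-m)\,\overline{\phi_+}=\cE(\xi,m),\qquad m=m(B).
\]
\end{lemma}

\begin{proof}
Let $y(B)=\omega^*(\xi,B)$ and $\phi=(V-y(B))^B$. By \eqref{eq:series}, $\phi(\pm B)=0$. So \eqref{eq:dB} gives $\partial_B\phi=-y'(B)\chi_B\ge0$. At a fixed $\theta$, the function $\phi$ vanishes when $B=|\theta|$. Hence $\phi\ge0$ on $I$ and $\phi\le0$ off $I$.

Put $\phi_+=\one_I\phi$ and $\phi_-=-\one_{I^c}\phi$. The equation for $\phi$ reads $W\phi_+-\phi_-=V-y$. Its mean is $\overline{\phi_-}=\overline{\phi_+}+y$, and the first identity follows. Next, $\partial_B\overline{\phi_+}=-y'm=\partial_B\cP$, and both $\overline{\phi_+}$ and $\cP$ vanish at $B=0$. So $\overline{\phi_+}=\cE-my$, which gives the second identity.
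\end{proof}

\section{Norm estimates for the transfer operators}\label{sec:norm}

We use the orthonormal basis $|\lambda\rangle=P_\lambda/\|P_\lambda\|$ and the facts (A1)--(A4) of Appendix~\ref{app}. Symmetric functions act by multiplication. Let $\Pi_{n,n'}$ be the orthogonal projection onto partitions with at most $n$ rows and $n'$ columns. In the next two lemmas $C$ depends only on $q$ and $t$.

\subsection{Partitions in a rectangle}

\begin{lemma}\label{lem:box}
Fix a type and $\xi<\xi_0$, and let $\Gamma^\xi=\exp\sum_kf_k\e^{k\xi}p_k$. Then
\[
\log\bigl\|\Pi_{n,n'}\Gamma^\xi\,\Pi_{n,n'}\bigr\|\le C+(n+n')\,\cE\Bigl(\xi,\frac n{n+n'}\Bigr).
\]
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_{n,n'}$ and apply Lemma~\ref{lem:Fermi} with $m=n/(n+n')$. Define $f'_k,f''_k$ by
\[
\sum_{k\ge1} f'_k\cos k\theta=\overline{\phi_-}-\phi_-,\qquad \sum_{k\ge1} w_k^{-1}f''_k\cos k\theta=\phi_+-\overline{\phi_+}.
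\]
Then $\Gamma^\xi=\Gamma'\Gamma''$, with $\Gamma'=\exp\sum f_k'p_k$ and $\Gamma''=\exp\sum f_k''p_k$. Multiplication only adds boxes, so
\[
\Pi\Gamma^\xi\Pi=(\Pi\Gamma'\Pi)(\Pi\Gamma''\Pi).
\]

In $n$ variables, $\Gamma'$ is multiplication by $\prod_{i\le n}\exp\sum_kf_k'z_i^k$. Since $\phi_-\ge0$, its modulus on the torus is at most $\exp(n\overline{\phi_-})$. By (A3), $\|\Pi\Gamma'\Pi\|\le C\exp(n\overline{\phi_-})$.

To $\Gamma''$ we first apply the duality (A2). In $n'$ variables it becomes multiplication by $\prod_{i\le n'}\exp\bigl(-\sum_kw_k^{-1}f''_k(-z_i)^k\bigr)$. Since $\phi_+\ge0$, the modulus is at most $\exp(n'\overline{\phi_+})$. By (A3) for $(t,q)$, $\|\Pi\Gamma''\Pi\|\le C\exp(n'\overline{\phi_+})$. Finally $n\overline{\phi_-}+n'\overline{\phi_+}=(n+n')\cE$.
\end{proof}

\begin{lemma}\label{lem:window}
Let $\ell=n+n'$ and $\xi,y\in\R$.
\begin{enumerate}[leftmargin=*]
\item We have $\log\|\Pi_{n,n'+1}\Gamma_\beta(\e^\xi)\Pi_{n,n'}\|-ny\le C+(\ell+1)\,\sP_\beta(\xi,y)$.
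\item Let $\sP_\gamma$ be the pressure of $\e^{p_1}$. Every unit vector $\psi=\Pi_{n,n'}\psi$ satisfies
\[
\e^\xi\Re\langle\psi,p_1\psi\rangle-ny\le C\e^\xi+\ell\,\sP_\gamma(\xi,y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to bound the logarithm of the norm by $C+(\ell+1)\cE_\beta(\xi,\frac n{\ell+1})$. For $\xi<0$ this is Lemma~\ref{lem:box}, and $\xi=0$ follows by continuity. The operator is multiplication by $\prod_{i\le n}(1+\e^\xi z_i)$ in $n$ variables, and $|1+\e^\xi z|=\e^\xi|1+\e^{-\xi}z|$ for $|z|=1$. By (A3), the norm at $\xi>0$ is at most $C\e^{n\xi}$ times the norm at $-\xi$. Now use \eqref{eq:reflectE}.

(2) By Jensen's inequality and $[p_1^*,p_1]=1/w_1$,
\[
\exp\bigl(2\Re\langle\psi,p_1\psi\rangle\bigr)\le\langle\psi,\e^{p_1+p_1^*}\psi\rangle=\e^{1/(2w_1)}\|\e^{p_1^*}\psi\|^2 .
\]
The operator $p_1^*$ removes boxes, so $\e^{p_1^*}\psi=(\Pi\e^{p_1}\Pi)^*\psi$. Apply Lemma~\ref{lem:box} at $\xi=0$ and use $\cE(\xi,m)=\e^\xi\cE(0,m)$.
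\end{proof}

\subsection{Slowly varying gauges}

For a function $\Phi$ on $\R$ we consider the linear statistic
\[
\sN(\Phi)=\sum_{x\in\mathbb Z+\frac12}\bigl(\one_{x\in\mathscr D(\lambda)}-\one_{x<0}\bigr)\,\Phi(x/L),
\]
viewed as a diagonal operator. Fix a type with $\xi_0>0$. A \emph{gauge} is a function $g\in C^{1,1}(\R\times[0,T])$ such that, for some $R$,
\[
(g_u,g_s)=(0,\omega^*(0,0))\quad\text{for }u\ge R,\qquad (g_u,g_s)=(0,\omega^*(0,\pi))\quad\text{for }u\le-R .
\]
We put $G_s=-L\,\sN(g(\cdot,s))$. From now on we omit integer parts in numbers of steps; they change the exponents below by $O(L)$.

\begin{proposition}\label{prop:gauge}
For every gauge,
\[
\log\bigl\|\e^{G_T}\,\Gamma^{TL}\,\e^{-G_0}\bigr\|\le L^2\int_0^T\!\!\int_\R\bigl[\sP(-g_u,g_s)+\one_{u<0}\,g_s\bigr]\,\d u\,\d s+O(L^{3/2}).
\]
\end{proposition}

\begin{proof}
The integrand vanishes for $|u|\ge R$, by \eqref{eq:ends}. By (A2), an $\alpha$-type for $(q,t)$ with gauge $g(u,s)$ is a $\beta$-type for $(t,q)$ with gauge $-g(-u,s)$. By \eqref{eq:reflectE}, the right-hand side is the same for both. So two cases remain.

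Let $\ell=\lceil\sqrt L\rceil$, and place walls at the multiples of $\ell$ in $[-2RL,2RL]$. They cut the half-integers into $O(\sqrt L)$ finite windows and two end windows. A window with $n$ particles and $n'$ holes encodes a partition in an $n\times n'$ rectangle. In the end windows one of $n,n'$ is infinite. Fix $s$, and in each window freeze $(\xi,y)=(-g_u,g_s)$ at some point.

A jump of one particle to the right multiplies $\e^{G_s}$ by $\e^{\xi+O(\ell/L)}$. Each of $G_{s+1/L}-G_s$ and $L^{-1}\partial_sG_s$ is a sum over windows of the terms $-y(n-n^0)+O(1)$. Here $n^0$ is the number of particles of $\varnothing$ in the window, and $n-n^0$ means $-n'$ in the left end window. The frozen values are exact in the end windows.

\emph{The case $\Gamma=\Gamma_\beta(b)$.} Split the nonnegative matrix $\e^{G_{s+1/L}}\Gamma\e^{-G_s}$ according to the occupation numbers of the windows in the initial partition. Each particle jumps by $0$ or $1$. By (A4), the pairs of particles separated by a given wall contribute a bounded factor to a matrix element. Hence each piece is bounded entrywise by $\e^{O(\sqrt L)}$ times the tensor product, over the windows, of the operators
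\[
\e^{-y(n-n^0)}\,\Pi_{n,n'+1}\Gamma_\beta(b\e^\xi)\Pi_{n,n'} .
\]
In this product each particle is assigned to the window in which it starts.

The pieces have orthogonal domains. At most one particle crosses each wall, so each final partition occurs in at most $2^{O(\sqrt L)}$ pieces. It is therefore enough to bound one piece, which we do with Lemma~\ref{lem:window}(1). For the end windows we let $n'\to\infty$ or $n\to\infty$ in that lemma; by \eqref{eq:ends} they contribute $O(1)$. Summing over the windows gives
\begin{equation}\label{eq:onestep}
L\int_\R\bigl[\sP(-g_u,g_s)+\one_{u<0}\,g_s\bigr]\,\d u+O(\sqrt L)
\end{equation}
as a bound for the logarithm of the norm of one step. We add these bounds over the $TL$ steps.

\emph{The case $\Gamma=\e^{p_1}$.} We compress to $|\lambda|\le n_0$ and let $n_0\to\infty$ at the end. The vector $\psi_s=\e^{G_s}\e^{sLp_1}\e^{-G_0}\psi_0$ solves $\partial_s\psi_s=LA_s\psi_s$, where
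\[
A_s=\e^{G_s}p_1\e^{-G_s}+L^{-1}\partial_sG_s .
\]
Write $p_1=\sum_c\pi_c$, where $\pi_c$ moves a particle across $c\in\mathbb Z$. Each $\pi_c$ has at most one nonzero entry in each row and column, and these entries are bounded. By (A4), $\pi_c$ differs in norm by $O(\kappa^d)$ from the same operator for the partition encoded by the window of $c$, where $d$ is the distance from $c$ to the walls. We discard the $\pi_c$ located on the walls.

So, up to an operator of norm $O(\sqrt L)$, $A_s$ preserves the occupation numbers and is the sum over the windows of $\e^\xi\Pi_{n,n'}p_1\Pi_{n,n'}-y(n-n^0)$. By Lemma~\ref{lem:window}(2), $\Re A_s$ is at most \eqref{eq:onestep}. Gronwall's inequality completes the proof.
\end{proof}

\section{Construction of the $g$-function}\label{sec:g}

\subsection{A regularized saddle point}

Let $I^+$ and $I^-$ be finite lists of types, all with $\xi_0>0$. For $j\in I^+$ let $\omega_j,\omega_j^*,\cP_j$ be the functions attached to the type. For $j\in I^-$ we reflect them:
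\[
\omega_j(\xi,B)=\omega(-\xi,B),\qquad \omega_j^*(\xi,B)=-\omega^*(-\xi,B),\qquad \cP_j(\xi,B)=-\cP(-\xi,B).
\]
In both cases $\omega_j^*$ is a conjugate of $\omega_j$ and $\d\cP_j=\omega_j\,\d\xi-m\,\d\omega_j^*$. We let $s=(s_j)$ range over a compact box $\prod_j[0,S_j]$. It corresponds to the specializations $\Gamma(\rho^\pm)=\prod_{j\in I^\pm}\Gamma_j^{s_jL}$, for which \eqref{eq:Omega} is $\Omega=\sum_js_j\omega_j$.

In general the saddle of $\Omega-um$ can reach the boundary of the strip and move along it. We add a small term that pins the two points of contact. Let $U(B)$ solve $(Z^{-2}U')'=-Z^{-2}$ with $U(0)=U(\pi)=0$. Then $\xi^2/2+U(B)$ is nonnegative and $Z$-harmonic, with conjugate $\pi\xi Z^{-2}U'$. For $\epsilon\in(0,1)$ we set
\[
\Omega^\epsilon=\Omega+\epsilon\bigl(\xi^2/2+U\bigr),\qquad Y=\Omega^\epsilon_\xi,\qquad X=\pi Z^{-2}\Omega^\epsilon_B .
\]
Then $Y$ is $Z$-harmonic with conjugate $X$. The critical points of $\Omega^\epsilon-um$ are the solutions of $Y=0$, $X=u$. By \eqref{eq:series}, $X$ and $Y$ are smooth up to the boundary near $\xi=0$. Let $u_0=X(0,0)$ and $u_\pi=X(0,\pi)$. These are affine functions of $s$, and $u_\pi<0<u_0$.

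\begin{lemma}\label{lem:arc}
For $u\in(u_\pi,u_0)$, the function $\Omega^\epsilon-um$ has exactly one critical point $z(u,s)$ in $\SS$, and it is a nondegenerate saddle. Set $z(u,s)=(0,0)$ for $u\ge u_0$ and $z(u,s)=(0,\pi)$ for $u\le u_\pi$. Then $z(u,s)$ is Lipschitz, and it takes values in a compact subset of $\SS\cup\{(0,0),(0,\pi)\}$.
\end{lemma}

\begin{proof}
The terms $\partial_\xi\omega_j$ with $j\in I^+$ are positive. Those with $j\in I^-$ are continuous and bounded on $\{\xi\ge0\}$, and they vanish on the boundary there. The last term of $Y$ is $\epsilon\xi$. So $Y>0$ on a connected neighborhood in $\SS$ of the two boundary rays $\{\xi>0\}$ and of the end $\xi=+\infty$. This neighborhood can be chosen independent of $s$. Likewise $Y<0$ near the rest of the boundary, apart from $(0,0)$ and $(0,\pi)$. At these two points $Y=0$ and $Y_\xi=\epsilon$.

By the maximum principle, every component of $\{Y>0\}$ meets the neighborhood above. So $\{Y>0\}$ is connected, and so is $\{Y<0\}$. Suppose that $Y$ and $\nabla Y$ both vanish at a point of $\SS$. The leading Taylor term of $Y$ there is a harmonic polynomial of degree at least $2$. So $Y$ has at least four sectors of alternating sign, which contradicts connectedness by the Jordan curve theorem.

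The zero set of $Y$, with the two boundary points added, is thus a compact one-dimensional manifold. It contains no loop, by the maximum principle. Hence it is a single arc from $(0,0)$ to $(0,\pi)$. By \eqref{eq:conj}, $X$ decreases strictly along it, and the Jacobian of $(X,Y)$ is $\pi Z^{-2}|\nabla Y|^2>0$. This gives uniqueness and nondegeneracy; the point is a saddle by the maximum principle. By the implicit function theorem, $z$ is $C^1$ on the compact convex set $\{(u,s):u_\pi\le u\le u_0\}$. The Lipschitz property follows.
\end{proof}

Evaluating at $z=z(u,s)$, we define
\begin{equation}\label{eq:g}
h^\epsilon(u,s)=\Omega^\epsilon(z)-u\,m(B),\qquad g(u,s)=(\Omega^\epsilon)^*(z)-u\,\xi .
\end{equation}
The gradient of $\Omega^\epsilon-um$ vanishes at a critical point, and so does that of its conjugate. For $u\notin(u_\pi,u_0)$ the point $z$ is constant. Hence $h^\epsilon$ and $g$ are $C^{1,1}$, and
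\begin{equation}\label{eq:grad}
h^\epsilon_u=-m,\qquad h^\epsilon_{s_j}=\omega_j,\qquad g_u=-\xi,\qquad g_{s_j}=\omega_j^* .
\end{equation}
In the variables $(u,s_j)$, the function $g$ is a gauge if $j\in I^+$, and $-g$ is a gauge if $j\in I^-$. Also $h^\epsilon=[-u]_+$ outside $(u_\pi,u_0)$.

\begin{lemma}\label{lem:pass}
The function $h^\epsilon$ is given by \eqref{eq:pass} with $\Omega^\epsilon$ in place of $\Omega$. As $\epsilon\downarrow0$, it decreases to $h$.
\end{lemma}

\begin{proof}
Let $u\in(u_\pi,u_0)$ and $F=\Omega^\epsilon-um$, and let $z$ be the saddle. We have $F\to+\infty$ as $|\xi|\to\infty$. On each boundary line, $F$ is nonincreasing for $\xi\le0$ and nondecreasing for $\xi\ge0$. At each of its finitely many jumps, the cluster values of $F$ lie between the two one-sided limits.

By the maximum principle, each component of $\{F<F(z)\}$ has in its closure a boundary point of continuity where $F<F(z)$. By the monotonicity just described, the component then contains a neighborhood in $\SS$ of $(0,0)$ or of $(0,\pi)$.

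The two descending sectors at $z$ lie in different components. Otherwise a closed curve through $z$ on which $F\le F(z)$ would enclose an ascending sector. So one of these components is adjacent to $(0,0)$ and the other to $(0,\pi)$. It follows that some path has maximum $F(z)$ and that no path has a smaller maximum.

The value \eqref{eq:pass} is at least $[-u]_+$. It is nonincreasing in $u$, and it is nondecreasing after adding $u$. This extends the equality to $u\notin(u_\pi,u_0)$. The last claim holds because $\xi^2/2+U$ is nonnegative and bounded on each path.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}(2)]
The function $\Omega-um$ is not constant. At a critical point, its leading nonconstant Taylor term is a harmonic polynomial of some degree $d\ge2$. So the point is isolated and the gradient has index $1-d$ there. Total indices in small discs persist for small $\epsilon$. By Lemma~\ref{lem:arc} there is at most one critical point, it has $d=2$, and it is the limit of $z(u,s)$ as $\epsilon\to0$. Lemma~\ref{lem:pass} gives the value of $h$, and differentiation gives $h'$.
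\end{proof}

\subsection{The sum rule}

Define
\[
\cR_j(s)=\int_\R\bigl[\cP_j+\one_{u<0}\,\omega_j^*\bigr]\bigl(z(u,s)\bigr)\,\d u,\qquad \Theta=\sum_j\cR_j\,\d s_j .
\]
By \eqref{eq:P} and \eqref{eq:grad}, the inner integral in Proposition~\ref{prop:gauge} equals $\cR_j$ for $j\in I^+$ and the gauge $g$. It equals $-\cR_j$ for $j\in I^-$ and the gauge $-g$.

Write $s=(s^+,s^-)$. Let $\mathfrak c$ be a path that first raises the coordinates of $s^+$ one at a time, from $(0,S^-)$ to $(S^+,S^-)$. It then lowers the coordinates of $s^-$ one at a time, ending at $(S^+,0)$. If $f_{j,k}$ are the coefficients of the type $j$, then (A1) shows that the partition function at $s=S$ is $\e^{L^2\Lambda+O(L)}$, where
\[
\Lambda=\sum_{i\in I^+,\,j\in I^-}S_iS_j\Lambda_{ij},\qquad \Lambda_{ij}=\sum_{k\ge1}\frac k{w_k}f_{i,k}f_{j,k}.
\]

\begin{proposition}\label{prop:sum}
We have $\int_{\mathfrak c}\Theta\to\Lambda$ as $\epsilon\to0$.
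\end{proposition}

\begin{proof}
Let $\partial_i=\partial/\partial s_i$. By \eqref{eq:grad}, the functions of $(u,s)$ satisfy $\partial_i\omega_j^*=\partial_j\omega_i^*$ and $\partial_i\xi=-\partial_u\omega_i^*$ almost everywhere. Using the formula for $\d\cP_j$, we obtain
\[
\partial_i\cR_j-\partial_j\cR_i=\int_\R\bigl(\omega_j\,\partial_i\xi-\omega_i\,\partial_j\xi\bigr)\,\d u=\int_{(0,0)}^{(0,\pi)}\bigl(\omega_j\,\d\omega_i^*-\omega_i\,\d\omega_j^*\bigr).
\]
The last integral is taken along the arc of Lemma~\ref{lem:arc}. The form is closed, by \eqref{eq:conj}. So we may move the arc to the segment $\xi=0$, where the integral becomes
\[
-\pi\int_0^\pi\bigl(\omega_j\,\partial_\xi\omega_i-\omega_i\,\partial_\xi\omega_j\bigr)Z^{-2}\,\d B .
\]
By \eqref{eq:series} and Lemma~\ref{lem:Krein}(3), this is $0$ if $i$ and $j$ belong to the same list. It is $-\Lambda_{ij}$ if $i\in I^+$ and $j\in I^-$. Hence $\Theta+\sum\Lambda_{ij}s_i\,\d s_j$ is exact, and
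\[
\int_{\mathfrak c}\Theta=\Lambda+\int_{0}^{(S^+,0)}\Theta-\int_0^{(0,S^-)}\Theta ,
\]
with both integrals on the right taken along straight segments.

We show that the first of them tends to $0$; the second is symmetric. Let $s=(\theta S^+,0)$ with $0<\theta\le1$ and $S^+\ne0$. Then $\Omega_\xi>0$ in $\SS$, so $Y=0$ forces $\xi\le0$. On $\{\xi\le0\}$ the series \eqref{eq:series} show that $X$ is bounded and that $\cP_j$ and $\omega_j^*$ are $O(\e^\xi)$. So the integrand of $\cR_j$ is bounded and has bounded support, uniformly in $\epsilon$ and $\theta$.

Fix $\theta$ and $u\ne0$, and let $(\xi,B)\in[-\infty,0]\times[0,\pi]$ be a limit point of $z(u,s)$ as $\epsilon\to0$. If $\xi=-\infty$, the integrand tends to $0$. If the limit is taken along values of $\epsilon$ with $u\notin(u_\pi,u_0)$, the integrand is $0$. In the remaining case $\Omega_\xi=0$ and $\pi Z^{-2}\Omega_B=u$ at the limit point. The first equation gives $B\in\{0,\pi\}$. Since $\Omega\ge0$ vanishes on the boundary there, the second gives $B=0$ if $u>0$ and $B=\pi$ if $u<0$. By \eqref{eq:ends} the integrand again tends to $0$. Dominated convergence completes the proof.
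\end{proof}

\section{Asymptotics for the Macdonald measure}\label{sec:shape}

In this section we prove Theorem~\ref{thm:shape}(1). Let $\Psi^\pm=\Gamma(\rho^\pm)1$, so that $\mathbb P(\lambda)=\cZ^{-1}\langle\lambda|\Psi^+\rangle\langle\lambda|\Psi^-\rangle$. We first assume that $\gamma^+,\gamma^->0$ and prove the following estimate. For $\Phi\in C_c^\infty(\R)$ and $|\delta|\le1$,
\begin{equation}\label{eq:laplace}
\limsup_{L\to\infty}L^{-2}\log\mathbb E\bigl[\e^{\delta L\sN(\Phi)}\bigr]\le\delta\int_\R\bigl(h-[-u]_+\bigr)\Phi'\,\d u+|\delta|\,\varpi(|\delta|),
\end{equation}
where $\varpi(\delta)\to0$ as $\delta\to0$. The function $\varpi$ will depend only on $q,t,\Phi,r$, on upper bounds for the masses of $\mathsf a^\pm,\mathsf b^\pm$, and on positive upper and lower bounds for $\gamma^\pm$.

\subsection{Finitely many types}

Suppose that $\Gamma(\rho^\pm)=\prod_{j\in I^\pm}\Gamma_j^{S_jL}$. We order $\mathfrak c$ so that its last ascending leg is the Plancherel one, and we call its coordinate $s\in[0,\gamma^+]$. Choose a smooth function $\varsigma(s)$ that vanishes for $s\le\gamma^+/2$ and has $\varsigma(\gamma^+)=1$. On this leg we use the gauge $g-\delta\varsigma(s)\Phi(u)$. On the other legs we use $g$ or $-g$.

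Let $G=-L\sN(g(\cdot,S))$. By the Cauchy--Schwarz inequality,
\[
\cZ\;\mathbb E\bigl[\e^{\delta L\sN(\Phi)}\bigr]\le\bigl\|\e^{G+\delta L\sN(\Phi)}\Psi^+\bigr\|\;\bigl\|\e^{-G}\Psi^-\bigr\| .
\]
We bound the first norm by applying Proposition~\ref{prop:gauge} along the ascending part of $\mathfrak c$. We bound the second along the descending part, traversed backwards. In both cases we start from the vector $1=|\varnothing\rangle$, which every $\e^{G_s}$ fixes. So the left-hand side of \eqref{eq:laplace} is at most $\int_{\mathfrak c}\Theta-\Lambda+D$, where
\[
D=\int_0^{\gamma^+}\!\!\int_\R\bigl[\sP_\gamma(\xi+\delta\varsigma\Phi',\,y-\delta\varsigma'\Phi)-\sP_\gamma(\xi,y)-\one_{u<0}\,\delta\varsigma'\Phi\bigr]\,\d u\,\d s
\]
and $(\xi,y)=(-g_u,g_s)$.

For $s\ge\gamma^+/2$, the point $(\xi,y)$ stays in a bounded set that does not depend on $\epsilon$. Indeed, let $\xi\ge0$ and $Y=0$. By \eqref{eq:series} and Lemma~\ref{lem:Krein}(3), the terms of $Y$ from $I^-$ have modulus at most $C\e^{-\xi}\sfs_1$. The others are nonnegative, and one of them is at least $\gamma^+\e^\xi\sfs_1/2\pi$. This bounds $\xi$ from above. The bound from below is symmetric, and $y=\e^\xi\sfc_1(B)$.

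By strict concavity of $\cE$, the function $\sP_\gamma$ is $C^1$. Its gradient at $(\xi,y)$ is $(\omega_\gamma,-m)=(h^\epsilon_s,h^\epsilon_u)$. Put $\tilde h=h^\epsilon-[-u]_+$. Uniform continuity of the gradient on bounded sets and an integration by parts in $u$ give
\[
D\le\delta\iint\bigl(\varsigma\,\tilde h_s\,\Phi'-\varsigma'\,\tilde h_u\,\Phi\bigr)\,\d u\,\d s+|\delta|\varpi(|\delta|)=\delta\int\tilde h(u,S)\,\Phi'(u)\,\d u+|\delta|\varpi(|\delta|).
\]
We let $\epsilon\to0$ and use Proposition~\ref{prop:sum} and Lemma~\ref{lem:pass}. This proves \eqref{eq:laplace} for finitely many types.

\subsection{General specializations}

Still assuming $\gamma^\pm>0$, take a fine grid in $(0,\frac{1+r}2]$ that avoids the atoms of $\mathsf a^\pm,\mathsf b^\pm$ and has $\frac{1+r}2$ as its last point. Round each $a_i^\pm,b_i^\pm$ up to the grid, and slightly increase the multiplicities and $\gamma^\pm$. For large $L$ this increases all coordinates of $\Psi^\pm$, and it leaves finitely many types.

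As the grid is refined, the change in $\lim L^{-2}\log\cZ$ tends to $0$, by (A1). The new function $\Omega$ is at least the old one and converges to it uniformly on each path, so the values \eqref{eq:pass} converge. Since $\varpi$ is uniform, \eqref{eq:laplace} follows in general.

We have $L^{-1}\sN(\Phi)=\int(h^L_\lambda-[-u]_+)\Phi'\,\d u+O(1/L)$. So \eqref{eq:laplace} and Chernoff's bound show that, for each $\Phi$, the integral $\int(h_\lambda^L-h)\Phi'\,\d u$ is small outside an event of probability $\e^{-cL^2}$. Both functions are $1$-Lipschitz. Finitely many test functions therefore suffice to make $h^L_\lambda-h$ almost constant on a given interval $[-R,R]$.

It remains to control large $|u|$. The straight path in \eqref{eq:pass} shows that $h=[-u]_+$ outside a bounded set. By (A1), $\mathbb E[x^{|\lambda|}]\le\e^{CL^2}$ for some $x>1$. So $|\lambda|\le ML^2$ outside an event of probability $\e^{-L^2}$, if $M$ is large. The function $h^L_\lambda-[-u]_+$ is monotone on each half-line, so it is then at most $M/R$ for $|u|\ge R$. This proves Theorem~\ref{thm:shape}(1) when $\gamma^\pm>0$.

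To remove this assumption, let $\eta>0$ and consider the pair $\mu\subset\lambda$ with law proportional to
\[
\langle\mu|\Psi^+\rangle\,\langle\lambda|\e^{\eta Lp_1}|\mu\rangle\,\langle\lambda|\Psi^-\rangle .
\]
The vector $\Psi^-$ is an eigenvector of $p_1^*$ with eigenvalue $O(L)$. So $\mu$ has the original law, $\lambda$ has the law with $\gamma^+$ increased by $\eta$, and $|\lambda|-|\mu|$ is Poisson with mean $O(\eta L^2)$. The difference $h^L_\lambda-h^L_\mu$ is nonnegative and $1$-Lipschitz. Hence it is at most $C\sqrt\eta$ outside an event of probability $\e^{-c\eta L^2}$. We increase $\gamma^-$ in the same way. As $\eta\downarrow0$ the functions \eqref{eq:pass} decrease to $h$, and the convergence is uniform. The proof is complete. \qed

\section{Large deviations}\label{sec:ldp}

In this section we prove Theorem~\ref{thm:ldp}. By (A1) and (A3), replacing $P_{\lambda^n/\lambda^{n-1}}(x_n)$ by $\langle\lambda^n|\Gamma_\alpha(x_n)|\lambda^{n-1}\rangle$ multiplies all weights by the same factor $\e^{O(L)}$. By (A2), every statement for $\alpha$-steps is equivalent to one for $\beta$-steps with $q,t$ exchanged. We work with $\beta$-steps.

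The slopes now satisfy $0\le J\le m\le1$. We keep the symbols $\triangle$ and $\sigma$ for this triangle and for
\begin{equation}\label{eq:sigmabeta}
\sigma(m,J)=\inf_\xi\bigl[\cE_\beta(\xi,m)-J\xi\bigr]=\inf_{\xi,y}\bigl[\sP_\beta(\xi,y)+ym-J\xi\bigr].
\end{equation}
The second formula shows that $\sigma$ is concave. It vanishes on the sides $J=0$ and $J=m$ by \eqref{eq:reflectE}, and on the side $m=1$ because $\cE_\beta(\xi,1)=[\xi]_+$. In the interior, the infimum is attained where $\omega_\beta=J$. So $\sigma$ is analytic there and $\d\sigma=\omega_\beta^*\,\d m-\xi\,\d J$. By \eqref{eq:conj},
\[
\det\operatorname{Hess}\sigma=-\frac{\partial_B\omega_\beta^*}{m'\,\partial_\xi\omega_\beta}=\frac{\pi^2}{Z^4},
\]
which is \eqref{eq:MA}.

\subsection{Upper bound}

A chain is described by the integers $\sfh(c,n)=\sfh_{\lambda^n}(c)$, subject to
\begin{equation}\label{eq:constraints}
\sfh(c,n)\le\sfh(c,n+1)\le\sfh(c-1,n)\le\sfh(c,n)+1 .
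\end{equation}
Its weight is the product of the pair factors in (A4) and of $\prod_nx_n^{|\lambda^n|-|\lambda^{n-1}|}$. The logarithm of the last product is $L^2(\iint h_s\log x+o(1))$ when $h^L\to h$. All jumps occur in a bounded macroscopic region.

For a height function on an $\ell\times\ell$ square, let $\mathsf w$ be the product of the factors of the pairs inside the square. Given disjoint squares, (A4) shows that the logarithm of the product of all pair factors equals $\sum\log\mathsf w$, up to a constant times the total perimeter plus the uncovered area of that region.

For $p=(m,J)\in\triangle$, let $\cZ_\ell(p,\delta)$ be the sum of $\mathsf w$ over the height functions on $\{0,\dots,\ell\}^2$ that satisfy $\sfh(0,0)=0$ and $|\sfh(c,n)+mc-Jn|\le\delta\ell$.

\begin{lemma}\label{lem:upper}
For all $p\in\triangle$, $\ \lim_{\delta\to0}\limsup_{\ell\to\infty}\ell^{-2}\log\cZ_\ell(p,\delta)\le\sigma(p)$.
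\end{lemma}

\begin{proof}
Fix $\xi$ and $y$. Give each jump inside the square an extra weight $\e^\xi$, and each particle an extra weight $\e^{-y}$ at each step. This multiplies every term by $\exp\bigl(\ell^2(J\xi-my+O(\delta))\bigr)$.

One step is now a matrix acting on the $2^\ell$ occupation patterns of a window. Fix the number of particles, and specify whether a particle enters on the left and whether one leaves on the right. By (A4), the resulting block is bounded entrywise by a constant times a submatrix of $\e^{-ny}\Pi_{n,n'+1}\Gamma_\beta(\e^\xi)\Pi_{n,n'}$. By Lemma~\ref{lem:window}(1), one step has norm at most $C\ell\exp((\ell+1)\sP_\beta(\xi,y))$. The sums over the first and last patterns cost $2^\ell$. Now use \eqref{eq:sigmabeta}.
\end{proof}

Let $\mathcal W_L(h,\delta)$ be the total weight of the chains with $\|h^L-h\|_\infty\le\delta$. Fix $h\in\mathcal H$ and $\eta>0$. For each slope $p$, choose $\delta_p\le\eta$ so small that $\limsup\ell^{-2}\log\cZ_\ell(p,\delta_p)\le\sigma(p)+\eta$.

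Call a macroscopic square of side $\varrho\le\eta$ \emph{good} if $h$ is differentiable at its lower left corner, with slope $p$, and two conditions hold. First, $h$ is within $\delta_p\varrho/4$ of its tangent plane on the square. Second, the mean of $\sigma(-h_u,h_s)$ over the square is within $\eta$ of $\sigma(p)$. By the theorems of Rademacher, Lebesgue, and Vitali, finitely many disjoint good squares cover the bounded region up to area $\eta$. The uncovered part carries at most $\e^{C\eta L^2}$ configurations. So Lemma~\ref{lem:upper} gives, as $\eta\to0$,
\begin{equation}\label{eq:UB}
\lim_{\delta\to0}\limsup_{L\to\infty}L^{-2}\log\mathcal W_L(h,\delta)\le\cS[h].
\end{equation}
We can also set aside one given square, keep its factor $\cZ_\ell$ unestimated, and apply this argument to the rest of the region.

\subsection{Sharpness of the local bound}

\begin{lemma}\label{lem:lower}
For every interior slope $p$ and every $\delta>0$, $\ \liminf_{\ell\to\infty}\ell^{-2}\log\cZ_\ell(p,\delta)\ge\sigma(p)$.
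\end{lemma}

\begin{proof}
Let $I^+=\{\Gamma_\beta(\e^{-1})\}$ and $I^-=\{\Gamma_\alpha(\e^{-1})\}$, with attached functions $\omega_+$ and $\omega_-$. Choose $z\in\SS$ with $(m,\omega_+)(z)=p$. Since $\partial_\xi\omega_+>0>\partial_\xi\omega_-$, there are $\nu>0$ and $u$ such that $z$ is a critical point of $\nu\omega_++\omega_--um$.

Consider the Macdonald process that starts at $\varnothing$, makes $2\nu L$ ascending $\beta$-steps, and returns to $\varnothing$ in $L$ descending $\alpha$-steps. Its partitions have at most $L$ rows and $2\nu L$ columns. Its total weight is $\e^{L^2\Lambda+O(L)}$, and its marginals are Macdonald measures \cite{BC14}. By Theorem~\ref{thm:shape}, its height function converges in probability, uniformly, to a Lipschitz function $h$. Near $(u,\nu)$ this function is smooth, and its slope at that point is $p$.

Let $\cS[h]$ be the sum of the functionals of the two legs, the second being read backwards. We claim that $\cS[h]\le\Lambda$. Let $g$ be the function \eqref{eq:g} along $\mathfrak c$. On the ascending leg, \eqref{eq:sigmabeta} bounds the integrand of $\cS$ by
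\[
\bigl[\sP(-g_u,g_s)+\one_{u<0}\,g_s\bigr]+\bigl[\tilde h_sg_u-\tilde h_ug_s\bigr],\qquad\tilde h=h-[-u]_+ .
\]
On the descending leg the same bound holds with $-g$ and with time reversed, which leaves the second bracket unchanged. That bracket is a Jacobian. Its integral over both legs is $0$, because $\tilde h$ vanishes for large $|u|$ and at the first and last times. So $\cS[h]\le\int_{\mathfrak c}\Theta$, and Proposition~\ref{prop:sum} proves the claim.

Now let $Q$ be a square of side $\varrho$ with corner $(u,\nu)$. Take $\varrho$ so small that $h$ is within $\delta\varrho/4$ of its tangent plane on $Q$. Almost all the weight is carried by any neighborhood of $h$. The upper bound with $Q$ set aside therefore gives
\[
\Lambda\le\cS[h]-\iint_Q\sigma(-h_u,h_s)\,\d u\,\d s+\liminf_{L\to\infty}L^{-2}\log\cZ_{\lfloor\varrho L\rfloor}(p,\delta).
\]
Use $\cS[h]\le\Lambda$, divide by $\varrho^2$, and let $\varrho\to0$.
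\end{proof}

\subsection{Lower bound}

The constraints \eqref{eq:constraints} bound differences of heights by integers. So height functions are closed under maxima and minima. Given boundary data that admit an extension, the largest extension at a point $P$ is $\min_{P'}(\sfh(P')+d(P',P))$. Here $P'$ runs over the boundary and $d$ is the path distance defined by the constraints. The smallest extension has a similar formula.

Let $h\in\mathcal H$. The function $\lfloor Lh(c/L,n/L)\rfloor$ satisfies \eqref{eq:constraints}. Truncate it between the smallest and the largest extension of the data $\mu_L,\lambda_L$. By the formulas above, this changes it by $o(L)$. We obtain a chain $\sfh_0$ whose rescaled height converges to $h$.

Take disjoint good squares as before. We keep $\sfh_0$ outside them, which costs a factor $\e^{-C\eta L^2}$. Consider one good square, of lattice side $\ell$ and slope $p$.

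If $p\in\partial\triangle$, we keep $\sfh_0$ on the square. It contains $O(\delta_p\ell^2)$ jumps, or $O(\delta_p\ell^2)$ particles that stay, or $O(\delta_p\ell^2)$ holes. Each pair in (A4) consists of a particle that jumps and one that stays, and they have a hole between them before or after the step. Since the factors decay exponentially, $\log\mathsf w(\sfh_0)\ge-C\delta_p\ell^2=\ell^2(\sigma(p)-C\delta_p)$.

If $p$ is interior, the linear function of slope $p$ satisfies all the constraints strictly. So $d(P',P)$ exceeds its increment by at least $c_p|P-P'|$, for some $c_p>0$. We may assume that $\delta_p\le\eta c_p$. Take any height function counted by $\cZ_\ell(p,\delta_p)$, and shift it to agree with $\sfh_0$ at the corner. Truncate it between the extreme extensions of $\sfh_0$ from the boundary of the square. The result has the boundary values of $\sfh_0$, and it is unchanged at distance more than $C\eta\ell$ from the boundary. The truncation is thus at most $\e^{C\eta\ell^2}$-to-one, and it changes $\log\mathsf w$ by at most $C\eta\ell^2$. By Lemma~\ref{lem:lower}, the square contributes at least $\exp(\ell^2(\sigma(p)-C\eta))$ for large $L$.

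All chains built in this way have $\|h^L-h\|_\infty\le C\eta$. Letting $\eta\to0$ gives, for every $\delta>0$,
\begin{equation}\label{eq:LB}
\liminf_{L\to\infty}L^{-2}\log\mathcal W_L(h,\delta)\ge\cS[h].
\end{equation}
The functions $h^L$ lie in a fixed compact set, and all their limit points belong to $\mathcal H$. Hence \eqref{eq:UB} and \eqref{eq:LB} imply that $\cS$ is upper semicontinuous, that $L^{-2}$ times the logarithm of the total weight converges to $\max\cS$, and that the large deviation principle holds. This proves Theorem~\ref{thm:ldp}. \qed

\appendix

\section{Macdonald symmetric functions}\label{app}

We collect what we use from \cite[Chapter~VI]{Mac95}. Fix $\kappa\in(\max\{q,t\},1)$ and write $(x)_\infty=\prod_{i\ge0}(1-xq^i)$.

\smallskip
\noindent\textbf{(A1) Scalar product} (Sections 2, 4, and 7). The $P_\lambda$ are orthogonal, $Q_\lambda=P_\lambda/\|P_\lambda\|^2$, and the adjoint of multiplication by $p_k$ is $p_k^*=(k/w_k)\,\partial/\partial p_k$. Consequently
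\[
\Bigl\langle\exp\sum_kf_kp_k,\ \exp\sum_kf_k'p_k\Bigr\rangle=\exp\sum_k\frac k{w_k}f_kf_k'
\]
for real coefficients. Moreover
\[
\langle\lambda|\Gamma(\rho)|\mu\rangle=\frac{\|P_\mu\|}{\|P_\lambda\|}\,P_{\lambda/\mu}(\rho)\ge0 .
\]

\smallskip
\noindent\textbf{(A2) Duality} (Section 5). The automorphism $p_k\mapsto(-1)^{k-1}w_k^{-1}p_k$ maps $|\lambda\rangle$ for the parameters $(q,t)$ to $|\lambda'\rangle$ for $(t,q)$. It is therefore unitary. It sends $\Gamma_\alpha(a)$ to $\Gamma_\beta(a)$. Transposition reflects the Maya diagram and exchanges particles and holes.

\smallskip
\noindent\textbf{(A3) Torus scalar product} (Section 9). In $n$ variables, $P_\lambda$ vanishes if $\lambda$ has more than $n$ rows. The others are orthogonal on $|z_1|=\dots=|z_n|=1$ for the nonnegative weight $\prod_{i\ne j}(z_i/z_j)_\infty/(tz_i/z_j)_\infty$. If the weight is normalized to have mass one, then
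\[
\|P_\lambda\|_n^2=\prod_{i<j\le n}\frac{N(\lambda_i-\lambda_j,j-i)}{N(0,j-i)},\qquad N(d,l)=\frac{(q^dt^l)_\infty\,(q^{d+1}t^l)_\infty}{(q^dt^{l+1})_\infty\,(q^{d+1}t^{l-1})_\infty}.
\]
The norm $\|P_\lambda\|^2$ is the same product with $n=\infty$.

We have $|\log N(d,l)|\le C\kappa^{d+l}$ for $d\ge0$ and $l\ge1$, and $\sum_{i\le n<j}\kappa^{j-i}$ is bounded. So the two norms are equivalent on the span of the $P_\lambda$ with at most $n$ rows, with constants that depend only on $q$ and $t$. Also $|\log\|P_\lambda\||$ is at most a constant times the number of rows of $\lambda$.

\smallskip
\noindent\textbf{(A4) Pieri rule} (Section 6). Let $\varphi(d,l)=N(d,l)/N(d-1,l)$ and $\theta_i=\lambda_i-\mu_i$. The coefficient of $P_\lambda$ in $\Gamma_\beta(b)P_\mu$ vanishes unless every $\theta_i$ is $0$ or $1$. In that case it equals
\[
b^{|\lambda|-|\mu|}\prod_{i<j,\ \theta_i=0,\ \theta_j=1}\varphi(\mu_i-\mu_j,j-i).
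\]
Multiplying by $\|P_\lambda\|/\|P_\mu\|$, taken from (A3), gives
\[
\langle\lambda|\Gamma_\beta(b)|\mu\rangle=b^{|\lambda|-|\mu|}\prod_{i<j,\ \theta_i\ne\theta_j}\varphi(d_{ij},j-i)^{1/2},\qquad d_{ij}=\max\{\lambda_i-\lambda_j,\ \mu_i-\mu_j\}\ge1 .
\]
The matrix elements of $p_1$ are the terms of first order in $b$. We have $|\log\varphi(d,l)|\le C\kappa^{d+l}$, and $d_{ij}+j-i$ is the larger of the distances between the two particles before and after the step. Thus each factor depends only on the configuration between the two particles, and its logarithm decays exponentially in their distance.

\end{document}
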